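\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\rd}{\mathrm d}
\newcommand{\rN}{\mathrm N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Brieskorn lattices and the critical values of a Morsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, without the Gauss-Manin connection, the $V$-filtration that the Brieskorn lattice induces on the Jacobian algebra of an arbitrary isolated hypersurface singularity. Any Morsification gives rise to a sharp inequality for chains of non-archimedean norms, and the $V$-filtration, hence the spectrum, is read on the unique chain for which equality holds.
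\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Brieskorn lattice} \cite{Bri70} of a germ $f:(\CC^n,0)\to(\CC,0)$ with an isolated critical point of Milnor number $\mu$ links the Hodge theory of vanishing cycles to commutative algebra. Its quotient by the image of the inverse Gauss-Manin operator $\theta$ is the Jacobian module
\[
\Omega_f=\Omega^n_{\CC^n,0}/\rd f\wedge\Omega^{n-1}_{\CC^n,0}=\bigl(\CC\{x\}/(\partial f)\bigr)\,\rd x,
\]
which thereby inherits a decreasing \emph{$V$-filtration}. The jumps $0<\alpha_1\le\dots\le\alpha_\mu<n$ of this filtration form the \emph{spectrum} of $f$ \cite{Var82,SS85,Sai89}. Multiplication by $f$ on the graded space has the Jordan type of the nilpotent part of the monodromy \cite{Var81}. The filtered module $\Omega_f$ thus contains all the Hodge numbers of the Milnor fibre.

The module $\Omega_f$ is elementary, but its filtration is not. If $f$ is convenient and nondegenerate with respect to its Newton polyhedron, the $V$-filtration is the Newton filtration \cite{VK85,Sai88}. The global counterpart of this fact \cite{DS03} is what allows Sabbah \cite{Sab18} to reduce the toric case of a conjecture of Katzarkov-Kontsevich-Pantev to the Hard Lefschetz theorem. For other singularities, one goes through a resolution or computes the connection itself \cite{Sch01}. Theorems of Mather-Yau type \cite{MY82} show that the Jacobian algebra, with the class of $f$, determines the singularity, but they give no formula. The purpose of this article is to describe the $V$-filtration of \emph{every} isolated singularity by commutative algebra alone.

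The Newton polyhedron is replaced with a Morsification $F(x,t)$ of $f$. Let $p_i(t)$ be its critical points, $c_i(t)$ its critical values, and $\kappa_i$ the order in $t$ of its Hessian at $p_i(t)$. Let $N_1<\dots<N_m$ be the orders of the differences $c_i-c_j$, and set $N_0=0$. The Jacobian algebra $A$ of $F$ is a lattice in a vector space over the field of Laurent series, so it defines a non-archimedean norm $\nu_0$ on that space. The discriminant curve $\prod_i(s-c_i(t))=0$ has a ring $\cO_k$ after $N_k$ rounds of blowing up, and this ring acts on the same space. We consider chains of norms $\nu_0,\nu_1,\dots,\nu_m$ such that $\cO_k$ preserves the balls of $\nu_k$. Our main result (Theorem \ref{th:main}) is that any such chain satisfies
\begin{equation}\label{eq:intro}
\sum_{k=1}^m\frac{d(\nu_{k-1},\nu_k)^2}{N_k-N_{k-1}}\ \ge\ \frac1{12}\sum_{i=1}^\mu\kappa_i,
\end{equation}
where $d$ is the distance in the Bruhat-Tits building. \emph{Equality holds for exactly one chain, and its first step induces the $V$-filtration on $A/tA\simeq\Omega_f$.} In particular, any chain realizing equality certifies the spectrum.

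For a weighted homogeneous singularity, the equality case is the formula of Hertling \cite{Her01} and Dimca \cite{Dim01} for the variance of the spectrum. Hertling conjectured that this formula persists as an inequality for all singularities, and a counterexample has recently been given in \cite{BKL26}. The equality case of \eqref{eq:intro} is an exact extension of the formula to all singularities. It yields upper and lower bounds for the variance. We also obtain a \L ojasiewicz inequality, with exponent $\alpha_\mu-\alpha_1$, between Hessians and gaps of critical values (Corollary \ref{cor:appl}).

The proof is transcendental. It rests on the $tt^*$ metric of Cecotti-Vafa \cite{CV91} and Hertling \cite{Her03}, whose positivity for tame functions is a theorem of Sabbah \cite{Sab08}. When the function is rescaled, this metric follows a path that minimizes a convex action, as in Donaldson's treatment of Nahm's equations \cite{Don84}. We show that, as $t\to0$, the path converges to the chain above. The idea that degenerating harmonic metrics give rise to maps into buildings is familiar, see e.g.\ \cite{KNPS15}. The action is a variant of the tau function of \cite{CV93}, and our computation of the constant $1/12$ is modelled on Hertling's extension of the $G$-function across the caustic \cite{Her01}. A related occurrence of the variance, in analytic torsion, is found in \cite{EF26}.

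In Section \ref{sec:tame} we recall the properties of the $tt^*$ metric of a tame polynomial and derive the estimates we need. In Section \ref{sec:V} we introduce the chains of norms, prove the theorem and give some applications.

\section{The Brieskorn lattice and the $tt^*$ metric of a tame polynomial}\label{sec:tame}

Fix a form of degree $\ell\ge4$ in $n$ variables with an isolated critical point. Let $B$ be the affine space of polynomials $P_u$ having this leading form. These polynomials are tame. Until the proof of Theorem \ref{th:main}, $\mu$ denotes their total Milnor number $(\ell-1)^n$ whenever they are involved. The following facts are known.

\begin{enumerate}
\item\label{it:G0}
The Brieskorn lattice of $P=P_u$,
\[
G_0=\Omega^n(\CC^n)[\theta]\big/(\theta\rd-\rd P)\Omega^{n-1}(\CC^n)[\theta],\qquad\theta^2\partial_\theta[\omega]=[P\omega],
\]
is $\CC[\theta]$-free of rank $\mu$. The spaces $H_u=G_0/\theta G_0=(\CC[x]/(\partial P_u))\,\rd x$ form a vector bundle $H$ on $B$. We denote by $K$ the multiplication by $P_u$ on $H_u$. Its eigenvalues $c_1,\dots,c_\mu$ are the critical values.

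\item\label{it:formal}
The completion $\widehat G_0=G_0\otimes\CC[\![\theta]\!]$ is the direct sum of the completed Brieskorn lattices of the critical points (cf.\ \cite{DS03}). Let $\widehat G{}_0^c$ be the sum of those with critical value $c$. Its reduction $H^c$ modulo $\theta$ is a generalized eigenspace of $K$. On $\widehat G{}_0^c[\theta^{-1}]$ the operator $\theta\partial_\theta-c/\theta$ has a regular singularity. Each element is a series of components in its generalized eigenspaces $M_\beta$ ($\beta\in\QQ$), on which it acts as $\beta+\rN$ with $\rN$ nilpotent. Multiplication by $\theta$ identifies $M_\beta$ with $M_{\beta+1}$. Set $V^\alpha=\prod_{\beta\ge\alpha}M_\beta$. Then $\widehat G{}_0^c\subset V^{>0}$, and the filtration induced on $H_u=\bigoplus_cH^c$ is the direct sum of the $V$-filtrations of the critical points. Its jumps are symmetric with respect to $n/2$ \cite{Var82,SS85,Sai89}.

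\item\label{it:metrics}
Two Hermitian metrics $g,g'$ on $H_u$ have a common orthogonal basis $(y_i)$. Their \emph{relative position} is the decreasing sequence of the numbers $\log(|y_i|_g/|y_i|_{g'})$, and $d(g,g')$ is its Euclidean length. This is the distance of a complete simply connected manifold of nonpositive curvature \cite[II.10]{BH99}. The velocity of a path is represented by the self-adjoint endomorphism $-\frac12g^{-1}\dot g$, and its covariant acceleration by the derivative of this endomorphism. Linear maps are given the Hilbert-Schmidt norm. We set
\[
W(g)=|K|_g^2-\sum_i|c_i|^2.
\]
In an orthonormal basis making $K$ upper triangular, $W=\sum_{i<j}|K_{ij}|^2$. Along a geodesic, $|K|^2$ is a sum of exponentials with nonnegative coefficients, so $W$ is convex. Its gradient is $-2[K,K^\dagger]$. In the same basis, the trace of $[K,K^\dagger]$ against $\mathrm{diag}(\mu,\dots,1)$ is $\sum_{i<j}(j-i)|K_{ij}|^2$, whence
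\begin{equation}\label{eq:grad}
|\grad W|^2\ge4\mu^{-3}W^2.
\end{equation}

\item\label{it:tt}
The Brieskorn lattices of the functions $e^wP_u$, written in the variable $z=e^w\theta$, underlie a variation of TERP structures of weight $n$ on $B\times\CC$ \cite{Her03,DS03}. It is pure and polarized \cite[\S4]{Sab08}. By \cite[Th.\,2.19]{Her03} (see also \cite[\S3]{HS08}), this provides, smoothly in $(u,w)$:
\begin{itemize}
\item a positive definite metric $h'$ on $H$, with Chern connection $D$;
\item a traceless self-adjoint endomorphism $\mathcal Q$;
\item a linear lifting $\sigma$ of $H_u$ to holomorphic sections of $G_0$ near $\theta=0$.
\end{itemize}
In the trivialization $\sigma$, the flat Gauss-Manin connection reads
\[
D+z^{-1}\vartheta+z\vartheta^\dagger+\Bigl(z^{-1}\mathcal U-\mathcal Q+\frac n2-z\,\mathcal U^\dagger\Bigr)\frac{\rd z}z,
\]
where $\mathcal U=e^wK$ and $\vartheta$ is the multiplication by $-\rd_{u,w}(e^wP_u)$.
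\end{enumerate}

Let us make \eqref{it:tt} explicit. The field $\partial_w+z\partial_z$ kills $\theta$, and $\sigma$ is the identity modulo $\theta$. Hence $h'^{-1}\partial_wh'=\mathcal Q-n/2$. As this is self-adjoint, $h'$ depends on $w$ only through $r=\operatorname{Re}w$. We set $h=h_u(r)=e^{nr}h'$ and $Q=-\mathcal Q$, and we denote $\partial_r$ by a dot. For a constant vector field $\partial_u$ on $B$, let $\phi$ be the multiplication by $\partial_uP_u$. The form of the connection and its flatness give
\begin{gather}
h^{-1}\dot h=-2Q,\qquad\dot Q=-2e^{2r}[K,K^\dagger]=e^{2r}\grad W,\qquad\tr Q=0,\label{eq:ode}\\
\theta\partial_\theta\sigma=\sigma\circ\bigl(\theta^{-1}K+Q+\tfrac n2-\theta e^{2r}K^\dagger\bigr),\qquad\dot\sigma=-2\theta e^{2r}\sigma\circ K^\dagger,\label{eq:sigma}\\
\partial_r(h^{-1}\partial_uh)=-2D_uQ=2e^{2r}[\phi,K^\dagger],\qquad D_uK=\phi+[\phi,Q].\label{eq:param}
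\end{gather}
The first assertion of the next lemma is a one-dimensional form of Simpson's main estimate \cite{Sim90}.

\begin{lemma}\label{lem:bounds}
We have $e^{2r}W(h_u(r))\le C_\mu$, with a constant depending only on $\mu$. The quantities $\sup_{r\ge0}|Q|$ and $\int_0^\infty e^{2r}W\rd r$ are locally bounded on $B$. Given a holomorphic frame of $H$ near $u_0$, there is $\Lambda>0$ such that, for $r\ge0$ and $u$ near $u_0$,
\[
d\bigl(h_u(r),h_{u_0}(r)\bigr)\le\Lambda e^{\Lambda r}|u-u_0|.
\]
\end{lemma}

\begin{proof}
By convexity, \eqref{eq:ode} and \eqref{eq:grad}, we have $\ddot W\ge aW^2$ for $|r-r_0|<1$, where $a=4\mu^{-3}e^{2r_0-2}$. The function $Z=24a^{-1}(1-(r-r_0)^2)^{-2}$ satisfies $\ddot Z\le aZ^2$ and is infinite at both ends. Thus $W-Z$ has no positive maximum, and $W(r_0)\le24/a$.

The second assertion follows from the first and from the identity
\[
\partial_r\bigl(\tfrac12|Q|^2-e^{2r}W\bigr)=-2e^{2r}W.
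\]
Since $|Q|$ is bounded, the matrices of $h^{\pm1}$ and $K^\dagger$ in the given frame are $O(e^{Cr})$, uniformly near $u_0$. Integrating the first equation of \eqref{eq:param} gives a bound of the same kind for $h^{-1}\partial_uh$. This proves the last assertion.
\end{proof}

The asymptotics of the $tt^*$ metric are known to be governed by the spectrum \cite{HS07,Sab10,Moc11}. We give a direct proof of the precise statement that we use.

\begin{proposition}\label{prop:growth}
Fix $u\in B$. Let $(x_i)$ be a basis of $H_u$ adapted to the decomposition $\bigoplus_cH^c$ and to the $V$-filtration, and let $\alpha_i$ be the order of $x_i$. As $r\to+\infty$, the metric $h_u(r)$ is at distance $o(r)$ from the metric for which the $x_i$ are orthogonal of length $e^{-(\alpha_i-n/2)r}$.
\end{proposition}

\begin{proof}
Both metrics have constant determinant, as $\tr Q=0$ and $\sum(\alpha_i-n/2)=0$. It is therefore enough to prove, for the dual basis, the upper bounds
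\begin{equation}\label{eq:dual}
|x_i^*|_{h(r)}\le e^{(\alpha_i-n/2+o(1))r}.
\end{equation}
Let $x_i\in H^c$. Multiplying $\sigma$ by $\exp(\bar ce^{2r}\theta)$ and replacing $\theta\partial_\theta$ with $\theta\partial_\theta-c/\theta$ changes $K$ into $K-c$ in \eqref{eq:sigma}. We can thus assume $c=0$.

Write the component of $\sigma$ in $M_\beta$ as $e^{(\beta-n/2)r}\Psi_\beta$, so that $\Psi_\beta=0$ for $\beta\le0$. As a linear form on $\widehat G_0$, $x_i^*$ factors through $\widehat G{}^0_0/(\widehat G{}^0_0\cap V^{>\alpha_i})$. Hence
\[
x_i^*=\sum_{\beta\le\alpha_i}e^{(\beta-n/2)r}\lambda_\beta\circ\Psi_\beta,
\]
with linear forms $\lambda_\beta$ independent of $r$. So \eqref{eq:dual} follows if each $|\Psi_\beta|$ grows subexponentially.

Set $U=e^rK$ and $Q_\beta=Q+n/2-\beta$. Identifying $M_\beta$ with $M_{\beta\pm1}$, we write \eqref{eq:sigma} as
\begin{align}
\rN\Psi_\beta&=\Psi_{\beta+1}U+\Psi_\beta Q_\beta-\Psi_{\beta-1}U^\dagger,\label{eq:a}\\
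\dot\Psi_\beta&=(n/2-\beta)\Psi_\beta-2\Psi_{\beta-1}U^\dagger.\label{eq:b}
\end{align}
Fix $\varepsilon>0$, and metrics on the $M_\beta$, compatible with these identifications, for which $|\rN|\le\varepsilon$. Let $\pi$ be the $h(r)$-orthogonal projector onto $H^0$, and $\pi'=1-\pi$. By Lemma \ref{lem:bounds}, $\gamma=e^rW^{1/2}$ is bounded and square integrable on $[0,\infty)$. Triangularize $K$ in an orthonormal basis that begins with a basis of $H^0$. This shows that
\[
\pi'U\pi=0,\qquad|U\pi|\le\gamma,\qquad|U^\dagger\pi|=|\pi U|\le\gamma,\qquad|U|=O(e^r).
\]
It also shows that, for large $r$, $\pi'U\pi'$ has an inverse of size $O(e^{-r})$ on the image of $\pi'$.

Choose $\beta_0>n$ such that $Q_\beta\le0$ for all $r\ge0$ and $\beta>\beta_0-1$. Set
\[
a_\beta=|\Psi_\beta\pi|,\qquad b_\beta=|\Psi_\beta\pi'|,\qquad a^2=\sum_{\beta\le\beta_0}a_\beta^2.
\]
Multiplying \eqref{eq:a} by $\pi'$ on the right gives
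\[
b_{\beta+1}\le Ce^{-r}(a_{\beta+1}+a_\beta+b_\beta)+Cb_{\beta-1}.
\]
By induction, $b_\beta=O(e^{-r}a)$ for $\beta\le\beta_0$.

Next, $a_\beta$ is the norm of the restriction of $\Psi_\beta$ to the fixed space $H^0$, whose metric has velocity $\pi Q\pi$. By \eqref{eq:b},
\[
\tfrac12\partial_ra_\beta^2=\operatorname{Re}\langle\Psi_\beta\pi Q_\beta\pi,\Psi_\beta\pi\rangle+O(\gamma a^2).
\]
For $\beta>\beta_0-1$, the first term is nonpositive. For $\beta\le\beta_0-1$, equation \eqref{eq:a} gives
\[
\Psi_\beta\pi Q_\beta\pi=\rN\Psi_\beta\pi+O\bigl((\gamma+e^{-r})a\bigr).
\]
Therefore $\frac12\partial_ra^2\le(\varepsilon+C\gamma+Ce^{-r})a^2$. Since $\int_0^r\gamma=O(\sqrt r)$, we obtain $|\Psi_\beta|=O(e^{2\varepsilon r})$ for $\beta\le\beta_0$. As $\varepsilon$ is arbitrary, this concludes the proof.
\end{proof}

Let $\Delta\subset B$ be the hypersurface where $K$ has a multiple eigenvalue. For $u\notin\Delta$, we set
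\[
S(u)=\int_0^\infty|Q|^2\rd r.
\]

\begin{corollary}\label{cor:minimal}
Let $u\notin\Delta$. Let $g(r)$, $r\ge0$, be a piecewise smooth path of metrics with $g(0)=h_u(0)$, equal for large $r$ to a fixed metric $g_\infty$ with $W(g_\infty)=0$. Denote its speed by $|\dot g|$. Then
\[
S(u)\le\int_0^\infty\bigl(|\dot g|^2+2e^{2r}W(g)\bigr)\rd r.
\]
In particular, $S$ is locally bounded on $B\smallsetminus\Delta$.
\end{corollary}

\begin{proof}
The convex function $W$ is minimal at $g_\infty$. So its gradient has a nonnegative scalar product with that of the convex function $d(\cdot,g_\infty)$. By \eqref{eq:ode}, $d(h(r),g_\infty)$ is then convex in $r$. It is $o(r)$ by Proposition \ref{prop:growth}, since all $\alpha_i$ equal $n/2$. It is thus nonincreasing.

For $\rho$ large, the integral over $[0,\rho]$ of $|\dot g|^2+2e^{2r}W(g)$ is convex along the geodesic homotopy from $h$ to $g$. Its Euler-Lagrange equation is \eqref{eq:ode}. Its derivative at $h$ therefore reduces to the boundary term $-\partial_rd(h(r),g_\infty)^2|_{r=\rho}$, which is nonnegative. We conclude by letting $\rho\to\infty$. For the last assertion, join $h_u(0)$ in unit time to a metric making the eigenlines of $K$ orthogonal.
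\end{proof}

\section{On the $V$-filtration of an isolated singularity}\label{sec:V}

\subsection{Chains of norms}\label{sec:chains}
Let $R=\CC\{t\}$, let $\KK$ be its fraction field, and let $v$ be the valuation with $v(t)=1$. We write norms additively. A \emph{norm} on $J=\KK^\mu$ is a function $\nu:J\to\RR\cup\{\infty\}$ which, in some basis $(y_i)$ called \emph{orthogonal}, takes the form
\[
\nu\Bigl(\sum a_iy_i\Bigr)=\min_i\bigl(v(a_i)+\nu(y_i)\bigr),\qquad\nu(y_i)\in\RR.
\]
The norm of an $R$-lattice is obtained by setting $\nu(y_i)=0$ on a basis of the lattice.

Two norms $\nu,\nu'$ have a common orthogonal basis. Their \emph{relative position} is the decreasing sequence of the numbers $\nu'(y_i)-\nu(y_i)$, and $d(\nu,\nu')$ is its Euclidean length. With this distance, the norms form a complete CAT(0) space, the Bruhat-Tits building of $\mathrm{GL}_\mu$. Its geodesics are obtained by interpolating linearly the values on a common orthogonal basis (cf.\ \cite{GI63,BT84} and \cite[II.10A]{BH99}).

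An endomorphism $a$ \emph{preserves} $\nu$ if $\nu(ay)\ge\nu(y)$ for all $y$. In an orthogonal basis, this reads
\begin{equation}\label{eq:preserve}
v(a_{ij})+\nu(y_i)-\nu(y_j)\ge0\quad\text{for all }i,j.
\end{equation}
It is a closed convex condition on $\nu$.

Let $A\subset R^\mu$ be an $R$-subalgebra of rank $\mu$, and let $c=(c_1,\dots,c_\mu)\in A$ have distinct components. Let
\[
0=N_0<N_1<\dots<N_m\qquad(m\ge1)
\]
be integers among which all the $v(c_i-c_j)$, $i\ne j$, occur. Let $\Pi_k$ be the partition of $\{1,\dots,\mu\}$ defined by the relation $v(c_i-c_j)\ge N_k$, and let $\Pi_{m+1}$ be the partition into singletons. Denoting by $e_\Sigma\in R^\mu$ the idempotent of a subset $\Sigma$, we set
\[
\cO_k=R\bigl[\,e_\Sigma,\ t^{-N_k}(c-c_i)e_\Sigma\ \big|\ \Sigma\in\Pi_k,\ i\in\Sigma\,\bigr]\subset R^\mu.
\]
Then $R[c]=\cO_0\subset\cO_1\subset\dots\subset\cO_m=R^\mu$.

For any $\psi\in R^\mu$, the ring $R[\psi]$ contains the idempotent of each fibre of $i\mapsto\psi_i(0)$, by the Chinese remainder theorem. It also contains the inverse of $\psi$ on each fibre where $\psi_i(0)\neq0$. In particular,
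\begin{equation}\label{eq:idem}
e_\Sigma\in\cO_k\quad\text{for all }\Sigma\in\Pi_{k+1}.
\end{equation}

An \emph{admissible chain} is a sequence of norms $\nu_\bullet=(\nu_0,\dots,\nu_m)$ such that $\nu_0$ is the norm of $A$ and every element of $\cO_k$ preserves $\nu_k$. For example, one can take the norm of $R^\mu$ for all $k\ge1$. The \emph{energy} of a chain is
\[
E(\nu_\bullet)=\sum_{k=1}^m\frac{d(\nu_{k-1},\nu_k)^2}{N_k-N_{k-1}}.
\]
We use the same formula for chains of Hermitian metrics.

Consider two chains $\nu_\bullet,\nu'_\bullet$ with the same origin in a CAT(0) space. Let $\nu''_\bullet$ be the chain of midpoints, and set $\delta_k=d(\nu_k,\nu'_k)$. The quadrilateral inequality \cite[Cor.\,2.1.3]{KS93} states that
\[
d(\nu''_{k-1},\nu''_k)^2\le\tfrac12d(\nu_{k-1},\nu_k)^2+\tfrac12d(\nu'_{k-1},\nu'_k)^2-\tfrac14(\delta_k-\delta_{k-1})^2.
\]
With the Cauchy-Schwarz inequality, it gives, for each $k\ge1$,
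\begin{equation}\label{eq:convex}
E(\nu''_\bullet)\le\tfrac12E(\nu_\bullet)+\tfrac12E(\nu'_\bullet)-\frac{\delta_k^2}{4N_k}.
\end{equation}

\begin{lemma}\label{lem:exist}
There is a unique admissible chain of minimal energy $E_{\min}$. Moreover:
\begin{enumerate}
\item[(a)] $E_{\min}$ does not change if the scalars are extended to $\KK(t^{1/l})$;
\item[(b)] every element of $A$ preserves the norms of the minimal chain;
\item[(c)] if $A$ is a product of algebras, the minimal chain is the orthogonal sum of the minimal chains of the factors, taken with the same integers $N_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissible chains form a nonempty closed convex set, and \eqref{eq:convex} shows that minimizing sequences are Cauchy. This gives existence and uniqueness.

Extension of scalars preserves distances and admissibility. By uniqueness, the minimal chain over $\KK(t^{1/l})$ is invariant under the cyclic Galois group. The eigenspaces $t^{j/l}J$ of this group are then orthogonal for each norm of the chain. These norms are thus the extensions of their restrictions to $J$, which proves (a).

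Likewise, the minimal chain is invariant under the units of $A$. Any element of $A$ is the sum of a unit and a constant, so (b) follows. By (b), the norms of the minimal chain split along the idempotents of $A$. A split chain is admissible if and only if its summands are, and energies add up. This proves (c).
\end{proof}

For $t>0$ small, we set $T=-\log t$. By means of an $R$-basis of $A$, we regard multiplication by $c$ as a complex matrix $K(t)$. It defines a function $W$ on Hermitian metrics as in Section \ref{sec:tame}\eqref{it:metrics}.

\begin{lemma}\label{lem:transfer}
Let $g_0(t),\dots,g_m(t)$ be Hermitian metrics on $\CC^\mu$, given for small $t>0$. Assume that $g_0(t)$ stays in a compact set and that $W(g_k(t))\le Ct^{2N_k}$ for $k\ge1$. Then
\[
\liminf_{t\to0}\,T^{-2}E(g_\bullet(t))\ge E_{\min}.
\]
\end{lemma}

\begin{proof}
We can assume that $g_0$ is the standard metric and that the lower limit is finite. Choose a sequence of values of $t$ realizing it, along which the relative position of $g_{k-1},g_k$, divided by $T$, converges to $(a_{k,i})_i$. Choose rational numbers $a^-_{k,i}<a_{k,i}<a^+_{k,i}$. Consider the statement:
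\begin{quote}
there exist positive Hermitian matrices $g_1,\dots,g_m$ such that $W(g_k)\le Ct^{2N_k}$ and the $i$th smallest eigenvalue of $g_{k-1}^{-1}g_k$ lies between $t^{2a^+_{k,i}}$ and $t^{2a^-_{k,i}}$.
\end{quote}
By quantifier elimination, it is equivalent to a Boolean combination of sign conditions on finitely many real convergent Puiseux series in $t$. It holds for arbitrarily small $t>0$. Hence it holds over the real closed field $\FF$ of these series.

We obtain Hermitian forms $g_k$ over $\FF(\sqrt{-1})$, and we set $\nu_k(y)=\frac12v(g_k(y,y))$. A basis orthogonal for $g_k$ is orthogonal for $\nu_k$. So the $\nu_k$ are norms defined over some $\KK(t^{1/l})$, and $\nu_0$ is the norm of $A$. The relative position of $\nu_{k-1},\nu_k$ has its entries in the intervals $[a^-_{k,i},a^+_{k,i}]$. These intervals are arbitrarily small, so by Lemma \ref{lem:exist}(a) it remains to check that $\nu_\bullet$ is admissible.

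In a suitable $g_k$-orthonormal basis, $K=K_0+K_1$, with $K_0$ diagonal and $K_1$ strictly upper triangular with entries of valuation at least $N_k$. Given $\Sigma\in\Pi_k$, choose $\zeta\in R$ with $v(\zeta-c_i)=N_k$ for all $i\in\Sigma$. Then $v(\zeta-c_i)<N_k$ for $i\notin\Sigma$, and
\[
\psi=t^{N_k}(\zeta-K)^{-1}=\bigl(1-(\zeta-K_0)^{-1}K_1\bigr)^{-1}\,t^{N_k}(\zeta-K_0)^{-1}
\]
has integral entries. As an element of $R^\mu$, $\psi$ has unit components exactly on $\Sigma$. Hence $e_\Sigma$ and $t^{-N_k}(\zeta-c)e_\Sigma$ belong to $R[\psi]$, and so they preserve $\nu_k$. These elements generate $\cO_k$.
\end{proof}

\subsection{The minimal chain of a Morsification, first part}\label{sec:first}
Let $u(t)$ be a germ of holomorphic arc in $B$, not contained in $\Delta$. After replacing $t$ with a root, the critical points $p_i(t)$ of $P_{u(t)}$ are holomorphic. Evaluation at these points embeds $A=R[x]/(\partial_xP_{u(t)})$ in $R^\mu$. We take for $c$ the class of $P_{u(t)}$, and we denote by $\nu_\bullet$ the minimal chain.

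\begin{proposition}\label{prop:first}
We have $\lim_{t\to0^+}S(u(t))/T=E_{\min}$. For each $\alpha$, the space $V^\alpha H_{u(0)}$ is the image of
\[
\bigl\{a\,\rd x\ \big|\ a\in A,\ \nu_1(a)\ge N_1(\alpha-n/2)\bigr\}.
\]
\end{proposition}

The idea is to turn the minimal chain into a path of metrics that competes with $h_{u(t)}(r)$. Convexity then forces the two paths to be close.

\begin{proof}
Choose polynomials $x_i$ inducing a basis of $H_{u(0)}$ as in Proposition \ref{prop:growth}. They form an $R$-basis of $A$ and a frame of $H$ near $u(0)$. We write $h_t$ for $h_{u(t)}$.

\smallskip
(1) \emph{Upper bound.} Fix $k\in\{1,\dots,m\}$. By \eqref{eq:idem}, both $\nu_{k-1}$ and $\nu_k$ split along $J=\bigoplus_{\Sigma\in\Pi_k}e_\Sigma J$. Choose a common orthogonal basis $(y_i)$ adapted to this decomposition. Parametrize the geodesic from $\nu_{k-1}$ to $\nu_k$ affinely as $\nu^N$, with $N\in[N_{k-1},N_k]$. Let $g_k^N(t)$ be the Hermitian metric for which the $y_i(t)$ are orthogonal of length $t^{\nu^N(y_i)}$. As $N$ varies, it describes a geodesic of length $Td(\nu_{k-1},\nu_k)$.

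For $i\in\Sigma\in\Pi_k$, the element $t^{-N}(c-c_i)e_\Sigma$ satisfies \eqref{eq:preserve} for $\nu^N$ at both ends of the interval. By linearity, it does so on the whole interval. The function $W$ is additive on orthogonal sums and unchanged when a scalar is added to $K$. Hence
\begin{equation}\label{eq:Wg}
W(g_k^N(t))\le Ct^{2N}.
\end{equation}

By \eqref{eq:idem}, $\nu_m$ has an orthogonal basis of eigenvectors of $K$. This basis gives in the same way a metric $g_\infty(t)$ with $W=0$. Metrics obtained from two orthogonal bases of the same norm stay at bounded distance as $t\to0$. We can therefore join
\[
h_t(0)\text{ to }g_1^0,\qquad g_k^{N_k}\text{ to }g_{k+1}^{N_k},\qquad g_m^{N_m}\text{ to }g_\infty
\]
by geodesics of bounded length. By convexity of $W$, the bound \eqref{eq:Wg} persists on them.

Fix $\varepsilon\in(0,1)$. Run through each of these short geodesics in unit time, and through the $k$th long one in time $(1-\varepsilon)(N_k-N_{k-1})T$. The parameter $N$ is reached at times $r\le(1-\varepsilon)NT+m+1$, where $e^{2r}W=O(e^{-2\varepsilon NT})$. Corollary \ref{cor:minimal} gives
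\[
S(u(t))\le TE_{\min}/(1-\varepsilon)+O(1/\varepsilon).
\]
Hence $\limsup S(u(t))/T\le E_{\min}$.

\smallskip
(2) \emph{Lower bound.} Set $h_{t,k}=h_t(N_kT)$. By Lemma \ref{lem:bounds}, $W(h_{t,k})\le C_\mu t^{2N_k}$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:CS}
\frac{d(h_{t,k-1},h_{t,k})^2}{(N_k-N_{k-1})T}\le\int_{N_{k-1}T}^{N_kT}|Q|^2\rd r,
\end{equation}
so $E(h_{t,\bullet})\le TS(u(t))$. Lemma \ref{lem:transfer} and Step (1) now show that both $S(u(t))/T$ and $E(h_{t,\bullet})/T^2$ tend to $E_{\min}$. They also show that \eqref{eq:CS} is an equality up to $o(T)$.

\smallskip
(3) \emph{Comparison of the paths.} The chain $(h_t(0),g_1^{N_1},\dots,g_m^{N_m})$ also has energy $T^2E_{\min}+o(T^2)$. By convexity of $W$, Lemma \ref{lem:transfer} applies to the chain of midpoints between it and $h_{t,\bullet}$. Then \eqref{eq:convex} gives $d(h_{t,1},g_1^{N_1})=o(T)$.

Let $0<s<1$, let $N=sN_1$ and $y=h_t(NT)$. Let $y'$ be the point at fraction $s$ of the geodesic from $h_{t,0}$ to $h_{t,1}$. The CAT(0) inequality reads
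\[
d(y,y')^2\le s(1-s)\Bigl(\frac{d(h_{t,0},y)^2}s+\frac{d(y,h_{t,1})^2}{1-s}-d(h_{t,0},h_{t,1})^2\Bigr).
\]
The sum of the first two terms in the bracket is at most $N_1T\int_0^{N_1T}|Q|^2\rd r$. So the bracket is $o(T^2)$ by Step (2). By convexity of the distance, $d(y',g_1^N)=o(T)$. Hence
\[
d\bigl(h_t(NT),g_1^N(t)\bigr)=o(T).
\]

\smallskip
(4) \emph{The first step of the chain.} Take moreover $N<1/\Lambda$, with $\Lambda$ as in Lemma \ref{lem:bounds}. Then
\[
d\bigl(h_t(NT),h_0(NT)\bigr)=O(t^{1-\Lambda N})\longrightarrow0.
\]
By Proposition \ref{prop:growth}, $g_1^N(t)$ is thus at distance $o(T)$ from the metric for which the $x_i$ are orthogonal of length $t^{N(\alpha_i-n/2)}$. For $a\in J$, we have $\nu^N(a)=\lim\log|a(t)|_{g_1^N}/\log t$. It follows that $(x_i)$ is orthogonal for $\nu^N$, with $\nu^N(x_i)=N(\alpha_i-n/2)$.

Therefore $V^\alpha$ is the image of $\{a\in A\mid\nu^N(a)\ge N(\alpha-n/2)\}$. On an $R$-basis of $A$ which is orthogonal for $\nu_1$, one sees that this image does not depend on $N\in(0,N_1]$.
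\end{proof}

\subsection{The minimal chain of a Morsification, second part}
Let $f:(\CC^n,0)\to(\CC,0)$ have an isolated critical point of Milnor number $\mu\ge2$. By a \emph{Morsification} we mean a germ $F\in\CC\{x,t\}$ with $F(x,0)=f$ such that, for small $t\ne0$, the critical points $p_1(t),\dots,p_\mu(t)$ near $0$ are nondegenerate and have distinct critical values $c_i(t)$. Replacing $t$ with a root, we assume that the $p_i$ are holomorphic. We apply Section \ref{sec:chains} to
\[
A=\CC\{x,t\}/(\partial_xF)\subset R^\mu,\qquad c=[F],
\]
where $N_1<\dots<N_m$ are the distinct numbers $v(c_i-c_j)$. We set $\kappa_i=v(\Hess_xF(p_i(t),t))$.

\begin{theorem}\label{th:main}
For any Morsification of any isolated hypersurface singularity, every admissible chain satisfies
\[
\sum_{k=1}^m\frac{d(\nu_{k-1},\nu_k)^2}{N_k-N_{k-1}}\ \ge\ \frac1{12}\sum_{i=1}^\mu\kappa_i.
\]
Equality holds for exactly one admissible chain. For this chain,
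\[
V^\alpha\Omega_f=\text{image of }\bigl\{a\,\rd x\ \big|\ a\in A,\ \nu_1(a)\ge N_1(\alpha-n/2)\bigr\}.
\]
In particular, the relative position of $\nu_0,\nu_1$ consists of the numbers $N_1(\alpha_i-n/2)$, where $\alpha_1,\dots,\alpha_\mu$ is the spectrum of $f$.
\end{theorem}

What remains to be done is the computation of $E_{\min}$. We return to the family $P_u$, and we let $\delta_j$ be equations of the irreducible components of $\Delta$.

\begin{lemma}\label{lem:log}
There are real numbers $\lambda_j$ such that $S+\sum_j\lambda_j\log|\delta_j|$ extends to a smooth function on $B$.
\end{lemma}

\begin{proof}
For an endomorphism $X$ independent of $r$, we have $\partial_rX^\dagger=2[Q,X^\dagger]$. From \eqref{eq:param} we deduce
\begin{align*}
\partial_u|Q|^2&=-2e^{2r}\tr\bigl(Q[\phi,K^\dagger]\bigr)=e^{2r}\partial_r\tr(\phi K^\dagger),\\
\partial_{\bar u}\tr(\phi K^\dagger)&=\tr\bigl(\phi\,(D_uK)^\dagger\bigr)=|\phi|^2+\tfrac12\partial_r|\phi|^2.
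\end{align*}
Let $Y$ be $|\phi|^2$ minus the sum of the squared moduli of the eigenvalues of $\phi$, so that $\dot Y=\partial_r|\phi|^2$. Then $\partial_u\partial_{\bar u}|Q|^2=\frac12\partial_r(e^{2r}\dot Y)$, that is,
\begin{equation}\label{eq:ddbar}
\partial_u\partial_{\bar u}\int_0^\rho|Q|^2\rd r=\tfrac12e^{2\rho}\dot Y(\rho)-\tfrac12\dot Y(0).
\end{equation}

On a compact subset of $B\smallsetminus\Delta$, $\phi$ is a polynomial in $K$ with bounded coefficients, and $|K|$ is bounded for $r\ge0$. Triangularizing $K$, we find $0\le Y\le CW$ there. Average \eqref{eq:ddbar} against $\chi(\rho-\rho_0)$, where $\chi\ge0$ is smooth, supported in $[0,1]$, and of integral $1$. After an integration by parts, the first term on the right is $O(\int_{\rho_0}^{\rho_0+1}e^{2r}W\rd r)$. By Lemma \ref{lem:bounds}, it tends boundedly to $0$ as $\rho_0\to\infty$.

The averaged integrals tend pointwise to $S$. They are locally uniformly bounded, and so are their Laplacians. They are thus equicontinuous. Hence $S$ is continuous on $B\smallsetminus\Delta$, where it satisfies, in the sense of distributions,
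\[
\partial_u\partial_{\bar u}S=-\tfrac12\partial_r|\phi|^2\big|_{r=0}.
\]

The right-hand side defines a smooth real $(1,1)$-form on all of $B$. It is closed by continuity, so it has a smooth potential $\psi$. The function $\psi-S$ is pluriharmonic on $B\smallsetminus\Delta$. It is locally bounded above on $B$, since $S\ge0$, and so extends to a plurisubharmonic function. Its $i\partial\bar\partial$ is a closed positive current supported on $\Delta$, hence a combination of the currents of integration on the components. The Poincar\'e-Lelong formula gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
(1) We first prove that $12E_{\min}=\sum_i\kappa_i$ for every arc as in Section \ref{sec:first}. By Proposition \ref{prop:first} and Lemma \ref{lem:log},
\[
E_{\min}=\sum_j\lambda_j\,v\bigl(\delta_j(u(t))\bigr).
\]
The product of the Hessians at the critical points is the determinant of multiplication by $\Hess P_u$ on $H_u$. It is a polynomial in $u$ which vanishes only on $\Delta$. Hence $\sum_i\kappa_i=\sum_jm_j\,v(\delta_j(u(t)))$ for some integers $m_j$. To show that $12\lambda_j=m_j$, it is enough to check the formula on one arc through a general point of each component of $\Delta$.

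Polynomials of degree less than $\ell$ take arbitrary $3$-jets at each point. So the $u$ for which $P_u$ has a critical point of Milnor number at least $3$ form a set of codimension at least $2$. We can thus assume that $P_{u(0)}$ has only critical points of type $A_1$ or $A_2$. By Lemma \ref{lem:exist}(c), we can treat them separately. A point of type $A_1$ contributes $0$ to both sides.

Near a point of type $A_2$, the family is $x^3-3s(t)^2x$, up to a change of coordinates, a sum of squares and a function of $t$. Set $b=v(s)$. The algebra is $R[x]/(x^2-s^2)$. Both Hessians have order $b$, and the difference of the critical values has order $3b=N_k$ for some $k$. In an admissible chain, $x/s$ preserves $\nu_k$, whereas $\nu_0(x/s)-\nu_0(1)=-b$. So the two entries of the relative position of $\nu_0,\nu_k$ differ by at least $b$, and
\[
E\ge\frac{d(\nu_0,\nu_k)^2}{3b}\ge\frac b6.
\]
Equality holds for the chain with orthogonal basis $1,x$ and $\nu_j(x)=-\nu_j(1)=\min(N_j,3b)/6$. This chain is admissible by \eqref{eq:preserve}, since the function acts as $-2s^2x$. Hence $12E_{\min}=2b$, as wanted.

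\smallskip
(2) We now globalize $F$. By finite determinacy, we can assume that $f$ is a polynomial. For $\ell$ large, we can also add to it any polynomial of degree at most $\ell$ vanishing to order $\ell-3$ at the origin. Such polynomials take arbitrary $1$-jets at any two points of $\CC^n\smallsetminus\{0\}$. A general choice thus gives a polynomial whose leading form has an isolated critical point, and whose other critical points are nondegenerate with distinct nonzero critical values.

For $\ell$ large, the corresponding space $B$ is a versal unfolding of the germ at $0$. After a change of the coordinates $x$ depending on $t$, $F$ is therefore the germ of $P_{u(t)}$ for an arc $u(t)$ not contained in $\Delta$. These changes of coordinates preserve $A$, $c$ and the $\kappa_i$. They multiply $\rd x$ by a unit, which is harmless by Lemma \ref{lem:exist}(b).

The algebra of the arc is the product of $A$ with copies of $R$. The latter contribute neither to the energy nor to the orders of the Hessians. The theorem now follows from Lemma \ref{lem:exist}, Proposition \ref{prop:first} and Step (1).
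\end{proof}

\subsection{Some applications}
We keep the notation of Theorem \ref{th:main}, and $\nu_\bullet$ is the minimal chain.

\begin{corollary}\label{cor:appl}
The following holds for any Morsification of an isolated singularity.
\begin{enumerate}
\item[(a)] We have $\nu_m(a)=\min_i\bigl(v(a(p_i))-\kappa_i/2\bigr)$. If all differences of critical values have the same order $N$, then $V^\alpha\Omega_f$ is spanned by the classes of the $a\,\rd x$, $a\in A$, with $v(a(p_i))\ge\kappa_i/2+N(\alpha-n/2)$ for all $i$.
\item[(b)] The variance of the spectrum satisfies
\[
\frac{\sum_i\kappa_i}{12N_m}\ \le\ \sum_i\Bigl(\alpha_i-\frac n2\Bigr)^2\ \le\ \frac{\sum_i\kappa_i}{12N_1}.
\]
\item[(c)] For each $i$, we have $\kappa_i\le(\alpha_\mu-\alpha_1)\max_{j\ne i}v(c_i-c_j)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The residue form $\langle a,a'\rangle=\sum_ia(p_i)a'(p_i)/\Hess F(p_i)$ is unimodular on $A$, by Grothendieck duality. Define the dual of a norm by
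\[
\nu^\vee(a)=\inf_{a'\neq0}\bigl(v\langle a,a'\rangle-\nu(a')\bigr).
\]
Duality is an isometry which changes the sign of relative positions, fixes $\nu_0$ and preserves admissibility. So it fixes the minimal chain. If $\cO_k$ contains the idempotent $e_i$ of the point $p_i$, then $\KK e_i$ is an orthogonal summand for both $\nu_k$ and the form. Self-duality then gives
\begin{equation}\label{eq:ei}
\nu_k(e_i)=-\kappa_i/2.
\end{equation}
For $k=m$, this proves (a).

Let $b^k$ be the relative position of $\nu_{k-1},\nu_k$, divided by $N_k-N_{k-1}$. By self-duality, its entries add up to $0$. We claim that
\begin{equation}\label{eq:major}
b^{k+1}_1+\dots+b^{k+1}_j\le b^k_1+\dots+b^k_j\qquad(1\le k<m,\ 1\le j\le\mu).
\end{equation}
The right-hand side is concave in $j$, so it is enough to treat the $j$ with $b_j^{k+1}>b_{j+1}^{k+1}$. Take a common orthogonal basis of $\nu_k,\nu_{k+1}$, ordered like $b^{k+1}$. Add $\eta>0$ to the values of $\nu_k$ on its first $j$ vectors.

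The generators of $\cO_k$ preserve both $\nu_k$ and $\nu_{k+1}$. So whenever \eqref{eq:preserve} is an equality for $\nu_k$ at an entry $(i,i')$, we have $b^{k+1}_i\ge b^{k+1}_{i'}$. The modified chain is therefore admissible for small $\eta$.

The $(k+1)$st term of the energy changes by $-2\eta\sum_{i\le j}b_i^{k+1}+O(\eta^2)$. The partial sums of the relative position of two norms $\nu,\nu'$ are the maxima of $\nu'-\nu$ on the exterior powers of $J$, so they satisfy the triangle inequality. Since the sum of squares is Schur convex, the $k$th term increases by at most $2\eta\sum_{i\le j}b_i^k+O(\eta^2)$. Minimality gives \eqref{eq:major}.

By \eqref{eq:major}, $|b^k|^2\le|b^1|^2=\sum_i(\alpha_i-n/2)^2$. As $E_{\min}=\sum_k(N_k-N_{k-1})|b^k|^2$, we obtain (b).

By \eqref{eq:major} again, all entries of all $b^k$ are at least $\alpha_1-n/2=-(\alpha_\mu-\alpha_1)/2$. Let $N_k=\max_{j\ne i}v(c_i-c_j)$. Then $e_i\in\cO_k$ by \eqref{eq:idem}, so
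\[
\nu_k(e_i)\ge\nu_k(1)\ge-N_k(\alpha_\mu-\alpha_1)/2.
\]
With \eqref{eq:ei}, this gives (c).
\end{proof}

\begin{remark}
Let $f$ be weighted homogeneous of degree $N$, with integral weights $w_i\le N/2$. Take $F=f-\sum\lambda_it^{N-w_i}x_i$ with general $\lambda_i$. Then $m=1$ and $\kappa_i=nN-2\sum_jw_j=N(\alpha_\mu-\alpha_1)$. So (b) is the formula of Hertling and Dimca, and (c) is an equality.

For an arbitrary $f$, the curve selection lemma turns (c) into the following statement. There is $C>0$ such that, for any member $\widetilde f$ of the universal unfolding which is close to $f$ and has $\mu$ distinct critical values, and any critical point $p$ of $\widetilde f$,
\[
|\Hess\widetilde f(p)|\ \ge\ C\min_{q\ne p}|\widetilde f(p)-\widetilde f(q)|^{\alpha_\mu-\alpha_1},
\]
where $q$ runs over the other critical points.
\end{remark}

\begin{example}
We illustrate how equality certifies the spectrum, in a case with two scales. Let
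\[
f=x_1x_2x_3+\sum_ix_i^{a_i}/a_i,\qquad\sum_i1/a_i=1-2\varepsilon<1,
\]
so that $\mu=\sum a_i-1$. Let $F=f-\sum\lambda_it^{1-1/a_i}x_i$ with general $\lambda_i$. We adjoin to $R$ the necessary root of $t$, which only rescales both sides of \eqref{eq:intro}.

Set $x_i=t^{1/a_i}y_i$. The critical points are given by $y_2y_3=t^{2\varepsilon}(\lambda_1-y_1^{a_1-1})$ and the two similar equations. For each $i$, there are $a_i-1$ points with $y_i^{a_i-1}\to\lambda_i$, and they have $\kappa=1$. There are two more points, where the $y_i$ have order $\varepsilon$ and opposite leading terms, and they have $\kappa=1+\varepsilon$. One finds $N_1=1$ and $N_2=1+\varepsilon$.

The algebra $A$ has the basis $1$, $x_i^j$ ($0<j<a_i$), $x_1x_2x_3$. The algebra $A'=R[y_1,y_2,y_3]$ contains $F/t$. By Nakayama's lemma, it has the basis $1$, $y_i^j$, $x_1x_2x_3/t$. It is the product of $R^{\mu-2}$ with the algebra of pairs congruent modulo $t^\varepsilon$.

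Let $\nu_1$ be the norm of $A'$ shifted by $-1/2$, and let $\nu_2$ be the norm of Corollary \ref{cor:appl}(a). This chain is admissible, and its energy is
\[
\frac12+\sum_i\frac{(a_i-1)(a_i-2)}{12a_i}+\frac{2(\varepsilon/2)^2}\varepsilon=\frac{\mu+2\varepsilon}{12}=\frac1{12}\sum_i\kappa_i.
\]
It is therefore the minimal chain. We recover the known spectrum: $1$, $2$ and the numbers $1+j/a_i$ with $0<j<a_i$.
\end{example}

\begin{remark}
Theorem \ref{th:main} concerns the $V$-filtration at the critical points. It does not describe the $V$-filtration at infinity of a degenerate tame function, which is the one that enters the conjecture of Katzarkov-Kontsevich-Pantev in \cite{Sab18}. On the other hand, the minimal chain is defined over any residue field. We do not know whether, in positive characteristic, its first step is independent of the Morsification. If it is, it would provide a notion of spectrum there.
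\end{remark}

\begin{thebibliography}{KNPS15}
\bibitem[BKL26]{BKL26} E.~Becerra, L.~Katzarkov, E.~Lupercio, \emph{A counterexample to Hertling's variance conjecture}, arXiv:2612.09166.
\bibitem[BH99]{BH99} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Bri70]{Bri70} E.~Brieskorn, \emph{Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen}, Manuscripta Math. \textbf{2} (1970).
\bibitem[BT84]{BT84} F.~Bruhat, J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France \textbf{112} (1984).
\bibitem[CV91]{CV91} S.~Cecotti, C.~Vafa, \emph{Topological--anti-topological fusion}, Nuclear Phys. B \textbf{367} (1991).
\bibitem[CV93]{CV93} S.~Cecotti, C.~Vafa, \emph{Ising model and $N=2$ supersymmetric theories}, Comm. Math. Phys. \textbf{157} (1993).
\bibitem[Dim01]{Dim01} A.~Dimca, \emph{Monodromy and Hodge theory of regular functions}, in New developments in singularity theory, Kluwer, 2001.
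\bibitem[Don84]{Don84} S.~Donaldson, \emph{Nahm's equations and the classification of monopoles}, Comm. Math. Phys. \textbf{96} (1984).
\bibitem[DS03]{DS03} A.~Douai, C.~Sabbah, \emph{Gauss-Manin systems, Brieskorn lattices and Frobenius structures (I)}, Ann. Inst. Fourier \textbf{53} (2003).
\bibitem[EF26]{EF26} D.~Eriksson, G.~Freixas i Montplet, \emph{Spectrum of singularities, analytic torsion and Calabi--Yau degenerations}, arXiv:2609.12849.
\bibitem[GI63]{GI63} O.~Goldman, N.~Iwahori, \emph{The space of $\mathfrak p$-adic norms}, Acta Math. \textbf{109} (1963).
\bibitem[Her01]{Her01} C.~Hertling, \emph{Frobenius manifolds and variance of the spectral numbers}, in New developments in singularity theory, Kluwer, 2001.
\bibitem[Her03]{Her03} C.~Hertling, \emph{$tt^*$ geometry, Frobenius manifolds, their connections, and the construction for singularities}, J. reine angew. Math. \textbf{555} (2003).
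\bibitem[HS07]{HS07} C.~Hertling, C.~Sevenheck, \emph{Nilpotent orbits of a generalization of Hodge structures}, J. reine angew. Math. \textbf{609} (2007).
\bibitem[HS08]{HS08} C.~Hertling, C.~Sevenheck, \emph{Twistor structures, $tt^*$-geometry and singularity theory}, Proc. Sympos. Pure Math. \textbf{78} (2008), arXiv:0807.2199.
\bibitem[KNPS15]{KNPS15} L.~Katzarkov, A.~Noll, P.~Pandit, C.~Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015).
\bibitem[KS93]{KS93} N.~Korevaar, R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993).
\bibitem[MY82]{MY82} J.~Mather, S.~S.-T.~Yau, \emph{Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. \textbf{69} (1982).
\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Asymptotic behaviour of variation of pure polarized TERP structure}, Publ. RIMS \textbf{47} (2011).
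\bibitem[Sab08]{Sab08} C.~Sabbah, \emph{Fourier-Laplace transform of a variation of polarized complex Hodge structure}, J. reine angew. Math. \textbf{621} (2008).
\bibitem[Sab10]{Sab10} C.~Sabbah, \emph{Fourier-Laplace transform of a variation of polarized complex Hodge structure, II}, Adv. Stud. Pure Math. \textbf{59} (2010).
\bibitem[Sab18]{Sab18} C.~Sabbah, \emph{Some properties and applications of Brieskorn lattices}, J. Singul. \textbf{18} (2018).
\bibitem[Sai88]{Sai88} M.~Saito, \emph{Exponents and Newton polyhedra of isolated hypersurface singularities}, Math. Ann. \textbf{281} (1988).
\bibitem[Sai89]{Sai89} M.~Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst. Fourier \textbf{39} (1989).
\bibitem[SS85]{SS85} J.~Scherk, J.~Steenbrink, \emph{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. \textbf{271} (1985).
\bibitem[Sch01]{Sch01} M.~Schulze, \emph{Algorithms for the Gauss-Manin connection}, J. Symbolic Comput. \textbf{32} (2001).
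\bibitem[Sim90]{Sim90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).
\bibitem[Var81]{Var81} A.~N.~Varchenko, \emph{On the monodromy operator in vanishing cohomology and the operator of multiplication by $f$ in the local ring}, Soviet Math. Dokl. \textbf{24} (1981).
\bibitem[Var82]{Var82} A.~N.~Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR Izv. \textbf{18} (1982).
\bibitem[VK85]{VK85} A.~N.~Varchenko, A.~G.~Khovanskii, \emph{Asymptotics of integrals over vanishing cycles and the Newton polyhedron}, Soviet Math. Dokl. \textbf{32} (1985).
\end{thebibliography}

\end{document}
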